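\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,natbib,fullpage,amsmath,hyperref}

\newcommand{\bl}[1]{{\mathbf #1}}
\newcommand{\bs}[1]{\boldsymbol #1}
\newcommand{\pBF}{p_{\rm BF}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\title{Bayes-assisted $p$-values with unknown variances:\\
the Behrens--Fisher test is valid and nearly optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article studies Bayes-assisted $p$-values for normal means when the
covariance of the data is not known up to a scalar. We first prove that
the Behrens--Fisher test never exceeds its nominal level, a long-standing
conjecture supported by the computations of Robinson (1976). The result
holds for every linear combination of any number of means, and for all
sample sizes, variances and levels. The proof also yields a strictly
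smaller valid $p$-value, and valid $p$-values that use indirect
information about the means. We then determine how much more indirect
information can achieve. With high probability, no valid $p$-value that
is unimodal in the estimate improves on the Behrens--Fisher $p$-value by
more than logarithmic factors, even if it is given the true variances.
Without unimodality, the best possible gain is one degree of freedom per
sample. Both bounds are uniform in the sample sizes and parameters.
Finally, we construct exactly uniform $p$-values from indirect data of any
dimension whose correlation with the direct data is completely unknown.
\end{abstract}

\section{Introduction}

A $p$-value can be derived from a Bayesian argument and still carry a
frequentist guarantee. For a statistic $Z$ that is standard normal under
the null hypothesis, \citet{hoff} showed that the tests with the highest
average power under a normal prior distribution have the $p$-value
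\begin{equation}
 p(Z,b)=1-|\Phi(Z+b)-\Phi(-Z)|, \label{eqn:fab}
\end{equation}
where $b$ is determined by the prior. This ``frequentist, assisted by
Bayes'' (FAB) $p$-value has a uniform null distribution whenever $b$ is
independent of $Z$. One may therefore estimate $b$ from the data of other
populations, using a linking model that need not be correct. The same idea
underlies the confidence intervals of \citet{pratt} and \citet{yuhoff}.

The exact guarantees in \citet{hoff} require a $z$- or $t$-statistic, and
enough knowledge of the covariance to separate it from the indirect data.
Otherwise the guarantees are asymptotic. This is a real restriction,
because indirect information is most wanted when samples are small. It
applies already to the comparison of two schools, or two treatments, that
have their own unknown variances. Two questions arise. Does a Bayesian
treatment of the unknown variances keep the frequentist guarantee? And can
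indirect information about the variances make the $p$-value smaller?

The first question is an old one. The test of \citet{behrens} and
\citet{fisher} refers a difference of sample means to a linear combination
of independent $t$-variables. \citet{jeffreys} derived it as a posterior
tail probability, and it reappeared as the generalized $p$-value of
\citet{tsui}. \citet{bartlett} observed that its rejection probability is
not equal to the nominal level, which began a long controversy.
\citet{robinson} reported from extensive computation that the rejection
probability always seems to be \emph{below} the nominal level. An
approximate bound was obtained by \citet{tang}, and asymptotic correctness
is known \citep{hannig}, but we are aware of no proof of the general
inequality. The alternatives have drawbacks of their own. Exactly similar
tests based on the sufficient statistics are necessarily irregular or
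randomized \citep{linnik}, and the exact test of \citet{scheffe} depends on
an arbitrary pairing of observations. The test of \citet{welch} is
approximate. Conservative tests based on $t$ tables were given by
\citet{hsu}, \citet{banerjee} and \citet{mickey}.

In this article we prove the inequality, for any linear combination of any
number of means (Theorem \ref{thm:bf}). The proof is short. The
Behrens--Fisher $p$-value is the posterior probability of a hypothesis
about variances, and on the logarithmic scale the complement of that
hypothesis is convex. The connection between the curvature of a region and
the calibration of its posterior probability in a location model is
familiar \citep{efron,fraser}, and supporting hyperplanes are used for
this purpose by \citet{martin}. The step taken here is to put the
Behrens--Fisher problem in that form. The argument also gives a strictly
smaller valid $p$-value, and FAB $p$-values that are valid under unequal
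variances.

We then answer the second question, up to logarithmic factors. Suppose a
valid $p$-value depends on the estimate, the standard errors and arbitrary
indirect information, and that it accepts an interval of values of the
estimate at each level. With high probability it is at least the
Behrens--Fisher $p$-value divided by a power of its logarithm (Theorem
\ref{thm:unimodal}). For completely unrestricted $p$-values the same is
true after one degree of freedom is added to each sample, and this bound
is attained (Theorem \ref{thm:all}). The constants do not depend on the
sample sizes or parameters. In particular, the additional degrees of
freedom in Welch's test and in the moderated $t$-test of \citet{smyth}
inflate the error rate of an individual test by an unbounded factor.

That outside information cannot increase power when a uniformly most
powerful test exists was emphasized by \citet{kopp}. With an unknown
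variance no such test exists at the usual levels, even for a one-sided
alternative \citep{lehmannstein}, so a different argument is needed. Ours
is a finite-sample version of the covering argument used by
\citet{bahadur} for likelihood ratio statistics. Our bounds concern the
error rate of each hypothesis separately. They do not conflict with
guarantees for moderated statistics that hold on average across hypotheses
\citep{ignsen,ignroq}.

The validity of the Behrens--Fisher $p$-value and its FAB version is
established in Section 2, and the limits on indirect information in
Section 3. Section 4 treats indirect data whose correlation with the
direct data is unknown, and constructs exactly uniform FAB $p$-values in
any dimension. Section 5 contains a discussion.

\section{Behrens--Fisher $p$-values}

\subsection{The null distribution of the posterior $p$-value}

Consider independent samples from $k$ normal populations with unknown
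means and variances, and a linear combination $\theta$ of the means with
nonzero coefficients. Let $X_i$ be the $i$th sample mean multiplied by its
coefficient, and let $S_i$ be the estimated standard error of $X_i$. The
sufficient statistics are then independent, with
\begin{equation}
 X_i\sim N(\mu_i,\sigma_i^2),\qquad
 W_i=\nu_iS_i^2\sim\sigma_i^2\chi^2_{\nu_i},\qquad i=1,\ldots,k,
 \label{eqn:model}
\end{equation}
where the $\nu_i$ are positive integers. The direct estimate of
$\theta=\sum\mu_i$ is $Y=\sum X_i$. We call a $p$-value $P$ for
$H:\theta=0$ \emph{valid} if $\Pr(P\le\alpha)\le\alpha$ for all
$\alpha\in[0,1]$ and all $(\bs\mu,\bs\sigma)$ that satisfy $H$.

Under the prior measure $\prod d\mu_i\,d\sigma_i/\sigma_i$, the posterior
distribution of $\theta-Y$ is that of $\sum S_iT_i$, with the $S_i$ held
fixed and the $T_i\sim t_{\nu_i}$ independent. The Behrens--Fisher
$p$-value is $\pBF(Y,\bs S)$, where
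\[
 \pBF(y,\bs s)=\Pr\Big(\Big|\sum_{i=1}^k s_iT_i\Big|\ge|y|\Big).
\]

\begin{thm}\label{thm:bf}
For all $k$, $\nu_1,\ldots,\nu_k$ and $\bs\sigma$, and all
$\alpha\in(0,1)$,
\[
 \Pr(\pBF(Y,\bs S)\le\alpha)\le\alpha\quad\text{if }\theta=0.
\]
The inequality is strict if $k\ge2$, and the supremum of the left side
over $\bs\sigma$ is $\alpha$.
\end{thm}

\begin{proof}
Let $Z'\sim N(0,1)$ and $V_i'\sim\chi^2_{\nu_i}/\nu_i$ be independent.
Each $T_i$ can be written as a standard normal variable divided by
$(V_i')^{1/2}$. Conditioning on the denominators gives
\begin{equation}
 \pBF(y,\bs s)=\Pr\Big(Z'^2\sum_i s_i^2/V_i'\ge y^2\Big).
 \label{eqn:mix}
\end{equation}
For a probability vector $\bs u$ put $G_{\bs u}(\bs v)=\prod v_i^{u_i}$ and
$g_{\bs u}(\bs s)=\prod(s_i^2/u_i)^{u_i}$, where factors with $u_i=0$ equal
one. By the weighted inequality of arithmetic and geometric means,
\begin{equation}
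 \sum_i\frac{s_i^2}{V_i'}\ \ge\ \prod_i\Big(\frac{s_i^2}{u_iV_i'}\Big)^{u_i}
 =\frac{g_{\bs u}(\bs s)}{G_{\bs u}(\bs V')}. \label{eqn:amgm}
\end{equation}
Hence, for every $\bs u$,
\begin{equation}
 \pBF(y,\bs s)\ \ge\ p_{\bs u}(y,\bs s):=
 \Pr\Big(\frac{Z'^2}{G_{\bs u}(\bs V')}\ge\frac{y^2}{g_{\bs u}(\bs s)}\Big).
 \label{eqn:pu}
\end{equation}

Now let $\sigma^2=\sum\sigma_i^2$, and apply this with the true weights
$\lambda_i=\sigma_i^2/\sigma^2$. If $\theta=0$, then $Z=Y/\sigma$ and
$V_i=S_i^2/\sigma_i^2$ have the same joint distribution as $Z'$ and the
$V_i'$. Since $S_i^2/\lambda_i=\sigma^2V_i$,
\[
 \frac{Y^2}{g_{\bs\lambda}(\bs S)}=\frac{Z^2}{G_{\bs\lambda}(\bs V)}.
\]
So $p_{\bs\lambda}(Y,\bs S)$ is the survival function of a continuous random
variable evaluated at that variable, and it is exactly uniform. The
inequality of the theorem follows from (\ref{eqn:pu}).

If $k\ge2$, equality in (\ref{eqn:amgm}) has probability zero, so
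(\ref{eqn:pu}) is strict for $y\ne0$. Both sides of (\ref{eqn:pu}) decrease
continuously and strictly from one to zero in $|y|$. For each $\bs s$
there is therefore an interval of $y$-values on which
$p_{\bs\lambda}\le\alpha<\pBF$, which gives strictness. Finally, fix
$(Z,\bs V)$ and $\sigma_1$, and let $\sigma_2,\ldots,\sigma_k\to0$. Then
$\pBF(Y,\bs S)$ converges to the two-sided $p$-value of the $t$-statistic
$Z/V_1^{1/2}$, which is uniform.
\end{proof}

Applying the theorem to $Y-\theta$ shows that the central $1-\alpha$
posterior interval for $\theta$ has frequentist coverage at least
$1-\alpha$ at every parameter value. Components with known variance can be
included by setting $V_i=V_i'=1$ in the proof of the inequality.

The proof used nothing about $Z^2$ except that its distribution is known
and continuous. Suppose $M_0,\ldots,M_k$ are independent mean squares with
$M_i/\psi_i\sim\chi^2_{\nu_i}/\nu_i$, and let $c_i>0$. The same argument,
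with $M_0/\psi_0$ in place of $Z^2$, shows that under the prior measure
$\prod d\psi_i/\psi_i$ the posterior probability of
\[
 \psi_0\le c_1\psi_1+\cdots+c_k\psi_k
\]
is a valid $p$-value for that hypothesis. Equation (\ref{eqn:mix}) is the
case $M_0=Y^2$. In the coordinates $\log\psi_i$ the alternative is a convex
set, and (\ref{eqn:amgm}) describes its supporting hyperplanes.

\subsection{Smaller $p$-values and FAB $p$-values}

The weights $\bs\lambda$ are unknown, but (\ref{eqn:pu}) holds for all weights
at once. Define
\[
 p_*(y,\bs s)=\max_{\bs u}\ p_{\bs u}(y,\bs s),
\]
where the maximum is over probability vectors.

\begin{thm}\label{thm:star}
The $p$-value $p_*(Y,\bs S)$ is valid. If $k\ge2$, then
$p_*(y,\bs s)<\pBF(y,\bs s)$ for all $y\neq0$, and for each
$\alpha\in(0,1)$ the level-$\alpha$ test based on $p_*$ has strictly higher
power than the Behrens--Fisher test at every alternative.
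\end{thm}

\begin{proof}
Validity follows from $p_*\ge p_{\bs\lambda}$. By dominated convergence,
$p_{\bs u}(y,\bs s)$ is jointly continuous in $y$ and $\bs u$ on the closed
simplex. The maximum is therefore attained and is continuous in $y$, and
the strict form of (\ref{eqn:pu}) gives $p_*<\pBF$. For each $\bs s$ it
follows that $p_*<\alpha<\pBF$ on an interval of $y$-values just inside the
Behrens--Fisher critical value. This event has positive probability at
every parameter value.
\end{proof}

Both $p$-values can be combined with indirect information about $\theta$.
Let $\hat p$ be $\pBF(Y,\bs S)$ or $p_*(Y,\bs S)$, and define its normal
score
\[
 \hat Z={\rm sign}(Y)\,\Phi^{-1}(1-\hat p/2).
\]
Recall from \citet{hoff} that (\ref{eqn:fab}) may be written as
$p(z,b)=\Pr(|Z'+b/2|\ge|z+b/2|)$ with $Z'\sim N(0,1)$.

\begin{cor}\label{cor:fab}
Let $b$ be any random variable independent of $(Y,\bs S)$. If $\theta=0$,
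then $\Pr(p(\hat Z,b)\le\alpha)\le\alpha$ for all $\alpha\le1/2$ and all
$\bs\sigma$.
\end{cor}

\begin{proof}
The uniform variable $p_{\bs\lambda}(Y,\bs S)$ is independent of the sign of
$Y$, so its normal score $N$ is standard normal. Since
$\hat p\ge p_{\bs\lambda}$, the score $\hat Z$ lies between zero and $N$.
Given $b$, the set $\{z:p(z,b)\le\alpha\}$ has the form
$(-\infty,z_l]\cup[z_h,\infty)$ and has normal probability
$\alpha\le1/2$. Thus $z_l<0<z_h$, and if $\hat Z$ belongs to the set then
so does $N$.
\end{proof}

For example, $b$ may come from any linking model fitted to populations
that do not enter the linear combination. Values of $p(\hat Z,b)$ above
$1/2$ can be reported as one if validity at all levels is wanted. For
$Y>0$ the FAB $p$-value tends to $\hat p/2$ as $b\to\infty$. When
$\hat p=\pBF$, $\theta/\sigma$ is bounded and all $\nu_i\to\infty$,
equation (\ref{eqn:mix}) gives $\hat Z-Y/\sigma\to0$ in probability. In
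this limit we recover the FAB $p$-value for known variances.

\section{Limits to the use of indirect information}

Corollary \ref{cor:fab} takes the variances from the direct data alone.
With small samples, one might hope to gain much more than a factor of two
by borrowing information about the variances as well. This section
determines what can be gained.

We represent indirect information by a random element $O$ that is
independent of $(\bs X,\bs W)$. A $p$-value must be valid whether or not
this information is accurate, so we require validity at all null values
of $(\bs\mu,\bs\sigma)$ with the distribution of $O$ held fixed. That
distribution is arbitrary. For instance, $O$ may consist of data from other
populations, or it may be a constant that happens to equal the true
parameter. It may also include auxiliary randomization, so by sufficiency
all functions of the original samples are covered.

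\subsection{Tail probabilities and likelihood ratios}

For a vector $\bs m$ of positive integers, let
\[
 q_{\bs m}(y,\bs w)=\Pr\Big(\Big|\sum_i(w_i/m_i)^{1/2}\,T_i\Big|\ge|y|\Big),
 \qquad T_i\sim t_{m_i}\text{ independent}.
\]
Then $q_{\bs\nu}(Y,\bs W)$ is the Behrens--Fisher $p$-value, and
$q_{\bs\nu+1}(Y,\bs W)$ is the same formula with each sum of squares
credited with one more degree of freedom. Define
\[
 Q(\bs r,\bs w)=\sum_i\frac{m_i}{2}\log\Big(1+\frac{r_i^2}{w_i}\Big),\qquad
 \Lambda(y,\bs w)=\min_{\sum r_i=y}Q(\bs r,\bs w),
\]
and write $\ell(x)=\log(e/x)$ for $0<x\le1$. By rescaling $\bs r$, one sees
that $\Lambda$ is a nondecreasing function of $|y|$.

\begin{lem}\label{lem:tail}
There are positive constants $c,C$ depending only on $k$ such that
\[
 c\,(1+\Lambda)^{-k/2}e^{-\Lambda}\ \le\ q_{\bs m}\ \le\
 (1+\Lambda)^{k-1}e^{-\Lambda},\qquad 1+\Lambda\le C\,\ell(q_{\bs m}).
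\]
\end{lem}

\begin{proof}
If $T\sim t_m$, then $(1+T^2/m)^{-1}$ has a beta$(m/2,1/2)$ distribution.
So $E=(m/2)\log(1+T^2/m)$ has density
\[
 g(x)=\frac{2\,e^{-x}(1-e^{-2x/m})^{-1/2}}{m\,B(m/2,1/2)},\qquad x>0.
\]
Because $e^xg(x)$ is decreasing, $E$ is stochastically smaller than a
standard exponential variable:
\begin{equation}
 \Pr(E\ge x)\le e^{-x}. \label{eqn:exp}
\end{equation}
Also $1-e^{-2x/m}\le2x/m$, and $m^{1/2}B(m/2,1/2)$ is bounded for $m\ge1$.
Thus $g(x)\ge c\,x^{-1/2}e^{-x}$, and
$\Pr(E\ge x)\ge c\,(1+x)^{-1/2}e^{-x}$.

Let $E_i$ correspond to $T_i$. The event defining $q_{\bs m}$ implies
$\sum E_i\ge\Lambda$, and by (\ref{eqn:exp}) its probability is at most
$e^{-\Lambda}\sum_{h<k}\Lambda^h/h!\le(1+\Lambda)^{k-1}e^{-\Lambda}$. If $\bs r$
attains the minimum $\Lambda$, the same event contains
$\{(w_i/m_i)^{1/2}T_i\ge|r_i|\text{ for all }i\}$. Multiplying the $k$ lower
tail bounds gives the first inequality. The last assertion follows from
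$q_{\bs m}\le Ce^{-\Lambda/2}$.
\end{proof}

Next let
\[
 L(\bs r,\bs w;\bs\tau)=\prod_i\tau_i^{-m_i}
 \exp\Big(-\frac{w_i+r_i^2}{2\tau_i^2}\Big),\qquad
 \bar L(\bs w)=\max_{\bs r,\bs\tau}L(\bs r,\bs w;\bs\tau).
\]
For fixed $\bs r$ the maximum over $\bs\tau$ occurs at
$\hat\tau_i^2=(w_i+r_i^2)/m_i$, and equals $e^{-Q(\bs r,\bs w)}\bar L(\bs w)$.
Since $x/(1+x)\le\log(1+x)$,
\begin{equation}
 \sum_i r_i^2/\hat\tau_i^2\le2Q(\bs r,\bs w). \label{eqn:rtau}
\end{equation}
For the true $\bs\sigma$ and a positive integer $K$, define the set of
typical sums of squares
\[
 \mathcal W=\big\{\bs w:\ |\log(w_i/(m_i\sigma_i^2))|\le K/\sqrt{m_i}
 \text{ for all }i\big\}.
\]
The variables $\sqrt\nu\log(\chi^2_\nu/\nu)$ converge in distribution as
$\nu\to\infty$, and so form a tight family. For $\bs m=\bs\nu$ or
$\bs m=\bs\nu+1$, we can therefore make $\Pr(\bs W\notin\mathcal W)$ as
small as we like with a $K$ that does not depend on $\bs\nu$ or $\bs\sigma$.

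\begin{lem}\label{lem:grid}
For each integer $j\ge1$ there is a set $\mathcal T_j$ of at most
$(2K+2j+1)^k$ vectors with the following property. If $\bs w\in\mathcal W$
and $Q(\bs r,\bs w)\le j$, then some $\bs\tau\in\mathcal T_j$ satisfies
\[
 L(\bs r,\bs w;\bs\tau)\ge e^{-j-k/4}\,\bar L(\bs w)
 \quad\text{and}\quad\sum_i r_i^2/\tau_i^2\le2j.
\]
\end{lem}

\begin{proof}
Let $\mathcal T_j$ consist of the vectors for which each
$\sqrt{m_i}\log(\tau_i^2/\sigma_i^2)$ is an integer in $[-K,K+2j]$. The
assumptions put $\sqrt{m_i}\log(\hat\tau_i^2/\sigma_i^2)$ in this interval.
Round it up, so that $\tau_i^2=\hat\tau_i^2e^{t_i}$ with
$0\le t_i\le1/\sqrt{m_i}$. The loss in $\log L$ from coordinate $i$ is
$(m_i/2)(t_i+e^{-t_i}-1)\le m_it_i^2/4\le1/4$. The second inequality
follows from (\ref{eqn:rtau}) and $\tau_i\ge\hat\tau_i$.
\end{proof}

\subsection{Unimodal $p$-values}

Call $P(y,\bs w,o)$ \emph{unimodal} if $\{y:P(y,\bs w,o)>\alpha\}$ is an
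interval, possibly empty, for all $\bs w$, $o$ and $\alpha$. This class
contains the one- and two-sided $t$-tests, with any standard error and
degrees of freedom computed from $(\bs W,O)$, as well as their FAB
versions. No symmetry or scale invariance is assumed.

\begin{thm}\label{thm:unimodal}
For each $k$ and $\eta>0$ there is a $c>0$ with the following property.
For all $\bs\nu$, every valid unimodal $p$-value $P$ and all $\bs\sigma$,
with probability at least $1-\eta$,
\[
 P(y,\bs W,O)\ \ge\ c\,\frac{\pBF(y,\bs S)}{\ell(\pBF(y,\bs S))^{2k+1}}
 \quad\text{for all }y\in\mathbb R.
\]
\end{thm}

\begin{proof}
Constants depend only on $k$ and $\eta$, and may change from line to line.
Take $\bs m=\bs\nu$, and choose $K$ so that
$\Pr(\bs W\notin\mathcal W)\le\eta/2$. The density $f_{\bs\tau}$ of $\bs W$
under standard deviations $\bs\tau$ is $L(\bl 0,\bs w;\bs\tau)$ times a
factor free of $\bs\tau$. For $\epsilon\in(0,1)$ and $j\ge1$, put
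$\alpha_j=\epsilon e^{-j}j^{-k-2}$ and
\[
 A_j=\{(\bs w,o):\ \bs w\in\mathcal W,\ \text{and }P(y,\bs w,o)\le\alpha_j
 \text{ for some }y\text{ with }\Lambda(y,\bs w)\le j\}.
\]
This set is measurable, since by unimodality only the endpoints of the
compact interval $\{y:\Lambda\le j\}$ need to be checked.

Fix $(\bs w,o)\in A_j$ and a corresponding $y$. Let $\bs r$ attain
$\Lambda(y,\bs w)$, and take $\bs\tau\in\mathcal T_j$ from Lemma
\ref{lem:grid}. By the Cauchy--Schwarz inequality,
\[
 \frac{y^2}{\sum\tau_i^2}\le z^2:=\sum_i\frac{r_i^2}{\tau_i^2}\le2j.
\]
Unimodality implies that $P\le\alpha_j$ on a half-line with endpoint $y$.
Under a null distribution with standard deviations $\bs\tau$, the estimate
$Y$ is independent of $(\bs W,O)$, and falls in this half-line with
probability at least $\Phi(-|z|)\ge c\,j^{-1/2}e^{-z^2/2}$. Since
$e^{-z^2/2}L(\bl 0,\bs w;\bs\tau)=L(\bs r,\bs w;\bs\tau)$, Lemma
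\ref{lem:grid} gives
\[
 {\Pr}_{\theta=0,\bs\tau}(P\le\alpha_j\mid\bs w,o)\,f_{\bs\tau}(\bs w)
 \ \ge\ c\,j^{-1/2}e^{-j}f_{\bs\sigma}(\bs w).
\]
Sum the left side over all of $\mathcal T_j$, and integrate over $A_j$. By
validity each term integrates to at most $\alpha_j$, so
\[
 {\Pr}_{\bs\sigma}(A_j)\le C\,j^{k+1/2}e^j\alpha_j=C\epsilon\,j^{-3/2}.
\]
Choose $\epsilon$ so that these probabilities sum to at most $\eta/2$.

With probability at least $1-\eta$, we have $\bs W\in\mathcal W$ and
$(\bs W,O)\notin\bigcup A_j$. For any $y$, taking
$j=\lfloor\Lambda\rfloor+1$ then gives
$P>\alpha_j\ge c\,e^{-\Lambda}(1+\Lambda)^{-k-2}$. The result follows from Lemma
\ref{lem:tail}.
\end{proof}

The theorem applies even when $O$ reports the true variances. A valid
$p$-value has to allow for the possibility that a variance is much larger
than reported and that its estimate is small by chance. Up to logarithmic
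factors, the Behrens--Fisher $p$-value is the probability of the most
plausible explanation of this kind. Let $F_\nu$ denote the $t_\nu$
distribution function.

\begin{cor}\label{cor:welch}
Let $P=2F_{\hat\nu}(-|Y|/\hat s)$, where $\hat\nu$ and $\hat s$ are positive
functions of $(\bs W,O)$, and suppose $\hat\nu>\min_i\nu_i$ with positive
probability. Then
\[
 \sup_{\alpha,\bs\sigma}\ {\Pr}_{\theta=0,\bs\sigma}(P\le\alpha)/\alpha=\infty.
\]
\end{cor}

\begin{proof}
Otherwise $\min(1,CP)$ is valid and unimodal for some $C\ge1$. Fix
$\bs\sigma$, and apply Theorem \ref{thm:unimodal} with
$\eta<\Pr(\hat\nu>\min\nu_i)$. Its bound then holds for all $y$ at some
$(\bs w,o)$ with $\hat\nu>\min\nu_i$. By symmetry
$\pBF(y,\bs s)\ge F_{\nu_i}(-|y|/s_i)$ for each $i$, so the bound decays no
faster than $|y|^{-\min\nu_i}$ divided by a power of $\log|y|$. This
contradicts $P=O(|y|^{-\hat\nu})$.
\end{proof}

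For $k\ge2$, Welch's degrees of freedom exceed $\min\nu_i$ with probability
one. For $k=1$, the corollary applies to moderated $t$-tests whose prior
parameters are fixed or are estimated from other populations.

In a smaller class of $p$-values the logarithms can be removed in the far
tail. Suppose $P$ is valid and is a nondecreasing function of each of
$S_1/|Y|,\ldots,S_k/|Y|$. Then $P(y,\bs s)$ is at least the null
probability that $S_h/|Y|\le s_h/|y|$ for all $h$. Letting every variance
except the $i$th tend to zero gives
\begin{equation}
 P(y,\bs s)\ge\max_i\,2F_{\nu_i}(-|y|/s_i). \label{eqn:mono}
\end{equation}
On the other hand, for $0<\delta<1$, the event $|\sum s_iT_i|\ge|y|$
requires either one term of size at least $(1-\delta)|y|$, or two terms of
size at least $\delta|y|/k$. Since $t$ tails are polynomial, the ratio of
$\pBF$ to the right side of (\ref{eqn:mono}) has upper limit at most $k$ as
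$|y|\to\infty$. The upper limit is at most one if the smallest $\nu_i$ is
unique.

\subsection{Arbitrary $p$-values}

Without unimodality, a test can reject only when the sample means are
close to the values predicted by the indirect information, as the most
powerful one-sample test of \citet{lehmannstein} does. The next result
shows that this is worth one degree of freedom per sample. Write
$p_+=q_{\bs\nu+1}(Y,\bs W)$.

\begin{thm}\label{thm:all}
For each $k$ and $\eta>0$ there are $c,C>0$ such that, for all $\bs\nu$ and
all $(\bs\mu,\bs\sigma)$:
\begin{enumerate}
\item every valid $p$-value $P(\bs X,\bs W,O)$ satisfies
${\Pr}_{\bs\mu,\bs\sigma}\big(P\ge c\,p_+/\ell(p_+)^{4k-1}\big)\ge1-\eta$;
\item some valid $p$-value satisfies
${\Pr}_{\bs\mu,\bs\sigma}\big(P\le C\,p_+\,\ell(p_+)^{k/2}\big)\ge1-\eta$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\bs m=\bs\nu+1$. The density of $(\bs X,\bs W)$ under means $\bs a$
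and standard deviations $\bs\tau$ is $L(\bs x-\bs a,\bs w;\bs\tau)$ times a
factor free of the parameters. Choose $K$ so that
\[
 \mathcal G=\{(\bs x,\bs w):\ \bs w\in\mathcal W,\
 |x_i-\mu_i|\le K\sigma_i\text{ for all }i\}
\]
has probability at least $1-\eta/2$.

For the first claim, we cover $\mathcal G\cap\{\Lambda\le j\}$ by a small
number of null distributions. Fix a point of this set, let $\bs r$ attain
$\Lambda$, and put $\hat{\bs a}=\bs x-\bs r$, so that $\sum\hat a_i=0$. Let
$\rho_i=\sigma_i+|\hat a_i-\mu_i|\le(K+1)\sigma_i+|r_i|$. We have
\[
 r_i^2\le w_i(e^{2j/m_i}-1)\le e^K\sigma_i^2\,m_i(e^{2j/m_i}-1)
 \le e^{K+2j}\sigma_i^2 .
\]
Also $\sigma_i^2\le e^K\hat\tau_i^2$, and $r_i^2\le2j\hat\tau_i^2$ by
(\ref{eqn:rtau}). Therefore
\begin{equation}
 0\le\log(\rho_i/\sigma_i)\le Cj\quad\text{and}\quad
 \rho_i\le C\sqrt j\,\hat\tau_i. \label{eqn:rho}
\end{equation}
By the first bound, one of the points $\mu_i\pm\sigma_i(e^{h/j}-1)$, with
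$h$ an integer in $[0,Cj^2]$, is within $\rho_i/j$ of $\hat a_i$. Round every
coordinate of $\hat{\bs a}$ to such a point, except for one coordinate with
the largest $\rho_i$. Determine that coordinate from $\sum a_i=0$. The
resulting $\bs a$ belongs to a fixed set of at most $Cj^{2k-2}$ null mean
vectors, and $\Delta_i=\hat a_i-a_i$ satisfies
\[
 |\Delta_i|\le k\rho_i/j\le C\hat\tau_i/\sqrt j\quad\text{for all }i.
\]
By concavity of the logarithm,
\[
 Q(\bs x-\bs a,\bs w)-Q(\bs r,\bs w)
 \le\sum_i\frac{|r_i||\Delta_i|+\Delta_i^2/2}{\hat\tau_i^2}\le C_0
\]
for an integer constant $C_0$.

Now apply Lemma \ref{lem:grid} to $\bs x-\bs a$, with $j+C_0$ in place of
$j$. We obtain a fixed family of at most $Cj^{3k-2}$ null distributions.
At each point of $\mathcal G\cap\{\Lambda\le j\}$, one of them has density at
least $ce^{-j}$ times the true density. Validity implies that
\[
 {\Pr}_{\bs\mu,\bs\sigma}(\mathcal G,\ \Lambda\le j,\ P\le\alpha_j)
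 \le Cj^{3k-2}e^j\alpha_j
\]
for any $\alpha_j$. Take $\alpha_j=\epsilon e^{-j}j^{-3k}$, with $\epsilon$
small enough that the sum over $j$ is at most $\eta/2$. Then
$P\ge c\,e^{-\Lambda}(1+\Lambda)^{-3k}$ with probability at least $1-\eta$, and
Lemma \ref{lem:tail} proves the first claim.

For the second claim we use a likelihood ratio, as in \citet{wasserman}.
The maximum of $L$ over the null hypothesis is $e^{-\Lambda}\bar L(\bs W)$.
Let
\[
 P=\min\{1,\ e^{-\Lambda}\bar L(\bs W)/L(\bs X-\bs\mu,\bs W;\bs\sigma)\}.
\]
Under any null distribution the reciprocal of this ratio has expectation
at most one, so $P$ is valid by Markov's inequality. With
$t_i=\log(W_i/(m_i\sigma_i^2))$,
\[
 \log\frac{\bar L(\bs W)}{L(\bs X-\bs\mu,\bs W;\bs\sigma)}
 =\sum_i\Big\{\frac{(X_i-\mu_i)^2}{2\sigma_i^2}
 +\frac{m_i}{2}(e^{t_i}-1-t_i)\Big\},
\]
which is at most $kK^2(1/2+e^K/4)$ on $\mathcal G$. So $P\le Ce^{-\Lambda}$ on
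$\mathcal G$, and Lemma \ref{lem:tail} completes the proof.
\end{proof}

\section{Exact FAB $p$-values with unknown correlation}

\subsection{Separating direct from indirect data}

So far the indirect information has been independent of the direct data.
This fails when, for example, many variables are measured on the same
subjects. Suppose the direct estimate $Y_0$ of $\theta$ and a vector
$\bs A_0\in\mathbb R^d$ of other estimates are jointly normal, with mean
$(\theta,\bs\xi)$ and a completely unknown covariance matrix. Suppose we also
have $\nu\ge3$ residual vectors $(Y_i,\bs A_i)$, $i=1,\ldots,\nu$. These are
normal with mean zero and the same covariance, and all $\nu+1$ vectors are
independent. The dimension $d$ may be much larger than $\nu$.

This is the canonical form of a multivariate linear model. It also covers
linear functions of the means of several samples with unequal covariance
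matrices: residual contrasts can be paired across samples as in
\citet{scheffe} and \citet{bennett}, with $\nu$ the smallest of the degrees
of freedom.

Let $\sigma^2>0$ be the variance of $Y_i$, let $\bs\beta$ be the coefficient in
the regression of $\bs A_i$ on $Y_i$, and let $\bs\Omega$ be the residual
covariance. Put $\bs\gamma=\bs\xi-\bs\beta\theta$. If the covariance were known,
the indirect information of \citet[Section 4.1]{hoff} would be
\[
 \bs A_0-\bs\beta Y_0\sim N_d(\bs\gamma,\bs\Omega).
\]
Substituting the usual estimate of $\bs\beta$ destroys its independence from
the $t$-statistic $T=Y_0/(\sum_{i\ge1}Y_i^2/\nu)^{1/2}$. We restore
independence with a rotation chosen from the direct data. Rotation
invariance has been used for other exact procedures with unknown
covariance by \citet{lauter} and \citet{dharamshi}.

Let $\bs Y=(Y_0,\ldots,Y_\nu)^\top$, let $\bl A$ have rows $\bs A_i^\top$, and
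let $\bl e_0=(1,0,\ldots,0)^\top$. Then
\begin{equation}
 \bl A=\bl e_0\bs\gamma^\top+\bs Y\bs\beta^\top+\bl E, \label{eqn:reg}
\end{equation}
where the rows of $\bl E$ are independent $N_d(\bl 0,\bs\Omega)$ vectors,
independent of $\bs Y$. Fix $\epsilon\in(0,1)$, and put
$\kappa=(1-\epsilon)^{1/2}$ and $R=Y_0/\|\bs Y\|=T/(\nu+T^2)^{1/2}$.

If $|R|\le\epsilon$, there are vectors $\bl g_1,\bl g_2\in\mathbb R^2$ with
squared lengths $\epsilon$ and inner product $R$. Let $\bl f_1,\bl f_2$ be
the first two coordinate vectors of $\mathbb R^{\nu-1}$. Then
$(\kappa\bl f_1,\bl g_1)$ and $(\kappa\bl f_2,\bl g_2)$ are unit vectors in
$\mathbb R^{\nu+1}$ with inner product $R$, as are $\bl e_0$ and
$\bs Y/\|\bs Y\|$. Gram--Schmidt orthogonalization gives an orthogonal
matrix, depending only on $\bs Y$, that maps the latter pair to the former.
Let $\bl H$ consist of its first $\nu-1$ rows, so that
\begin{equation}
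 \bl H\bl H^\top=\bl I,\qquad\bl H\bl e_0=\kappa\bl f_1,\qquad
 \bl H\bs Y=\kappa\|\bs Y\|\bl f_2. \label{eqn:H}
\end{equation}
We take the indirect data to be $\|\bs Y\|$ and $\tilde{\bl A}=\bl H\bl A$.

\subsection{Uniformity and efficiency}

Let $Z=\Phi^{-1}(F_\nu(T))$. The event $|R|\le\epsilon$ has the form
$|Z|\le\zeta$ for a constant $\zeta$. Let $b$ be any real-valued function of
$(\|\bs Y\|,\tilde{\bl A})$, for instance one obtained by fitting a linking
model. With $Z'$ an independent standard normal variable, define
\[
 P=\begin{cases}
 \Pr\big(|Z'|>\zeta\ \text{ or }\ |Z'+b/2|\ge|Z+b/2|\ \big|\ Z,b\big)
   &\text{if }|Z|\le\zeta,\\
 2\Phi(-|Z|)&\text{if }|Z|>\zeta.
 \end{cases}
\]
For $b=0$ this is the usual two-sided $p$-value of the $t$-test.

\begin{thm}\label{thm:cov}
Let $\alpha_0=2\Phi(-\zeta)$. Then $\alpha_0\le(1-\epsilon^2)^{\nu/2}$, and for
every $d$, every $\bs\xi$ and every covariance matrix:
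\begin{enumerate}
\item given $\bs Y$ with $|Z|\le\zeta$, the rows of $\tilde{\bl A}$ are
independent and normal with covariance $\bs\Omega$ and means
$\kappa\bs\gamma$, $\kappa\|\bs Y\|\bs\beta$, $\bl 0,\ldots,\bl 0$;
\item $P$ is exactly uniformly distributed if $\theta=0$;
\item $p(Z,b)\le P\le p(Z,b)+\alpha_0$ if $|Z|\le\zeta$, and $P\le\alpha_0$
otherwise.
\end{enumerate}
\end{thm}

\begin{proof}
Since $1+T^2/\nu=(1-R^2)^{-1}$, the bound on $\alpha_0$ is (\ref{eqn:exp}).
By (\ref{eqn:reg}) and (\ref{eqn:H}),
\[
 \tilde{\bl A}=\kappa\bl f_1\bs\gamma^\top
 +\kappa\|\bs Y\|\bl f_2\bs\beta^\top+\bl H\bl E.
\]
Given $\bs Y$, the matrix $\bl H$ is fixed and has orthonormal rows, which
proves the first claim.

If $\theta=0$, then $Z$ is standard normal. It is a function of
$\bs Y/\|\bs Y\|$, and so is independent of $\|\bs Y\|$. By the first claim,
the conditional distribution of $\tilde{\bl A}$ depends on $\bs Y$ only
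through $\|\bs Y\|$. Hence $Z$ and $b$ are independent given $|Z|\le\zeta$.
On this event, $(P-\alpha_0)/(1-\alpha_0)$ is the conditional tail
probability of the continuous statistic $|Z+b/2|$, so $P$ is uniform on
$(\alpha_0,1)$. The complementary event has probability $\alpha_0$, and on it
$P$ is uniform on $(0,\alpha_0)$. This proves the second claim. The third
follows from the definition of $P$ and the union bound.
\end{proof}

Thus the first row of $\tilde{\bl A}$ provides the known-covariance
indirect information with its precision multiplied by $1-\epsilon$, and the
$p$-value increases by at most $e^{-\nu\epsilon^2/2}$. Neither cost depends
on $d$. The remaining indirect data provide estimates of the covariance:
$\|\bs Y\|^2/(\nu+1)$ estimates $\sigma^2$, the second row divided by
$\kappa\|\bs Y\|$ estimates $\bs\beta$, and the other rows estimate $\bs\Omega$.

Suppose now that $\nu\to\infty$ and $\epsilon=\nu^{-1/4}$, with $d$ and the
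canonical parameters fixed. This corresponds to local alternatives on the
scale of the original observations. The three estimates are then
consistent, $\kappa\to1$, $\alpha_0\to0$ and $\Pr(|Z|\le\zeta)\to1$. If $b$ is a
continuous function of these estimates and the first row, then by the
continuous mapping theorem $P$ converges in distribution to the
corresponding FAB $p$-value for known covariance. For normal data, the
asymptotic uniformity in \citet[Section 4.3]{hoff} can therefore be
replaced by exact uniformity, with no asymptotic loss of power.

\section{Discussion}

For a linear combination of normal means, averaging over the unknown
variances with the scale-invariant prior gives a valid $p$-value at every
sample size. It can be reduced, both without indirect information (Theorem
\ref{thm:star}) and with it (Corollary \ref{cor:fab}). Theorem
\ref{thm:unimodal} shows, however, that its heavy tail is forced by the
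requirement of validity, at least for tests with interval acceptance
regions. This is most relevant when samples are small and very small
$p$-values are needed, as in screening studies. Substantial gains from
sharing variance information in such studies depend on an assumption
linking the variances, or on an error rate that is averaged across
hypotheses.

The results have several limitations. All of them assume normal sampling.
The powers of the logarithm in Theorems \ref{thm:unimodal} and
\ref{thm:all} have not been optimized, so these theorems describe orders of
magnitude and do not rank tests at a conventional level such as $0.05$.
Their constants depend on $k$, and the Behrens--Fisher $p$-value can be
very conservative for a combination of many small samples. We have not
shown that $p_*$ is admissible. The construction in Section 4 depends on a
choice of basis, and with unequal covariance matrices it uses only the
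smallest of the degrees of freedom. It would be useful to have a version
that, like $\pBF$, depends only on the sufficient statistics.

\begin{thebibliography}{99}

\bibitem[Bahadur(1967)]{bahadur}
Bahadur, R.~R. (1967). An optimal property of the likelihood ratio
statistic. \emph{Proc.\ Fifth Berkeley Symp.\ Math.\ Statist.\ Probab.} 1,
13--26.

\bibitem[Banerjee(1961)]{banerjee}
Banerjee, S.~K. (1961). On confidence interval for two-means problem based
on separate estimates of variances and tabulated values of $t$-table.
\emph{Sankhy\=a A} 23, 359--378.

\bibitem[Bartlett(1936)]{bartlett}
Bartlett, M.~S. (1936). The information available in small samples.
\emph{Proc.\ Cambridge Philos.\ Soc.} 32, 560--566.

\bibitem[Behrens(1929)]{behrens}
Behrens, W.~U. (1929). Ein Beitrag zur Fehlerberechnung bei wenigen
Beobachtungen. \emph{Landwirtschaftliche Jahrb\"ucher} 68, 807--837.

\bibitem[Bennett(1951)]{bennett}
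Bennett, B.~M. (1951). Note on a solution of the generalized
Behrens--Fisher problem. \emph{Ann.\ Inst.\ Statist.\ Math.} 2, 87--90.

\bibitem[Dharamshi et~al.(2024)]{dharamshi}
Dharamshi, A., Neufeld, A., Gao, L.~L., Bien, J. and Witten, D. (2024).
Decomposing Gaussians with unknown covariance. arXiv:2409.11497.

\bibitem[Efron and Tibshirani(1998)]{efron}
Efron, B. and Tibshirani, R. (1998). The problem of regions.
\emph{Ann.\ Statist.} 26, 1687--1718.

\bibitem[Fisher(1935)]{fisher}
Fisher, R.~A. (1935). The fiducial argument in statistical inference.
\emph{Ann.\ Eugenics} 6, 391--398.

\bibitem[Fraser(2011)]{fraser}
Fraser, D.~A.~S. (2011). Is Bayes posterior just quick and dirty
confidence? \emph{Statist.\ Sci.} 26, 299--316.

\bibitem[Hannig et~al.(2006)]{hannig}
Hannig, J., Iyer, H. and Patterson, P. (2006). Fiducial generalized
confidence intervals. \emph{J.\ Amer.\ Statist.\ Assoc.} 101, 254--269.

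\bibitem[Hoff(2019)]{hoff}
Hoff, P.~D. (2019). Smaller $p$-values via indirect information.
arXiv:1907.12589.

\bibitem[Hsu(1938)]{hsu}
Hsu, P.~L. (1938). Contribution to the theory of ``Student's'' $t$-test as
applied to the problem of two samples. \emph{Statist.\ Res.\ Mem.} 2, 1--24.

\bibitem[Ignatiadis and Roquain(2026)]{ignroq}
Ignatiadis, N. and Roquain, E. (2026). Empirical Bayes prepivoting under
group invariance: false discovery rate control and moderated $t$-tests.
arXiv:2609.26764.

\bibitem[Ignatiadis and Sen(2025)]{ignsen}
Ignatiadis, N. and Sen, B. (2025). Empirical partially Bayes multiple
testing and compound $\chi^2$ decisions. \emph{Ann.\ Statist.} 53.

\bibitem[Jeffreys(1940)]{jeffreys}
Jeffreys, H. (1940). Note on the Behrens--Fisher formula.
\emph{Ann.\ Eugenics} 10, 48--51.

\bibitem[Kopp-Schneider et~al.(2020)]{kopp}
Kopp-Schneider, A., Calderazzo, S. and Wiesenfarth, M. (2020). Power gains
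by using external information in clinical trials are typically not
possible when requiring strict type I error control. \emph{Biom.\ J.} 62,
361--374.

\bibitem[L\"auter(1996)]{lauter}
L\"auter, J. (1996). Exact $t$ and $F$ tests for analyzing studies with
multiple endpoints. \emph{Biometrics} 52, 964--970.

\bibitem[Lehmann and Stein(1948)]{lehmannstein}
Lehmann, E.~L. and Stein, C. (1948). Most powerful tests of composite
hypotheses. I. Normal distributions. \emph{Ann.\ Math.\ Statist.} 19,
495--516.

\bibitem[Linnik(1968)]{linnik}
Linnik, Yu.~V. (1968). \emph{Statistical Problems with Nuisance
Parameters}. American Mathematical Society.

\bibitem[Martin(2024)]{martin}
Martin, R. (2024). Which statistical hypotheses are afflicted with false
confidence? arXiv:2404.16228.

\bibitem[Mickey and Brown(1966)]{mickey}
Mickey, M.~R. and Brown, M.~B. (1966). Bounds on the distribution functions
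of the Behrens--Fisher statistic. \emph{Ann.\ Math.\ Statist.} 37, 639--642.

\bibitem[Pratt(1963)]{pratt}
Pratt, J.~W. (1963). Shorter confidence intervals for the mean of a normal
distribution with known variance. \emph{Ann.\ Math.\ Statist.} 34, 574--586.

\bibitem[Robinson(1976)]{robinson}
Robinson, G.~K. (1976). Properties of Student's $t$ and of the
Behrens--Fisher solution to the two means problem. \emph{Ann.\ Statist.} 4,
963--971.

\bibitem[Scheff\'e(1943)]{scheffe}
Scheff\'e, H. (1943). On solutions of the Behrens--Fisher problem, based on
the $t$-distribution. \emph{Ann.\ Math.\ Statist.} 14, 35--44.

\bibitem[Smyth(2004)]{smyth}
Smyth, G.~K. (2004). Linear models and empirical Bayes methods for
assessing differential expression in microarray experiments.
\emph{Stat.\ Appl.\ Genet.\ Mol.\ Biol.} 3, Article 3.

\bibitem[Tang and Tsui(2007)]{tang}
Tang, S. and Tsui, K.-W. (2007). Distributional properties for the
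generalized $p$-value for the Behrens--Fisher problem.
\emph{Statist.\ Probab.\ Lett.} 77, 1--8.

\bibitem[Tsui and Weerahandi(1989)]{tsui}
Tsui, K.-W. and Weerahandi, S. (1989). Generalized $p$-values in
significance testing of hypotheses in the presence of nuisance parameters.
\emph{J.\ Amer.\ Statist.\ Assoc.} 84, 602--607.

\bibitem[Wasserman et~al.(2020)]{wasserman}
Wasserman, L., Ramdas, A. and Balakrishnan, S. (2020). Universal inference.
\emph{Proc.\ Natl.\ Acad.\ Sci.} 117, 16880--16890.

\bibitem[Welch(1947)]{welch}
Welch, B.~L. (1947). The generalization of ``Student's'' problem when
several different population variances are involved. \emph{Biometrika} 34,
28--35.

\bibitem[Yu and Hoff(2018)]{yuhoff}
Yu, C. and Hoff, P.~D. (2018). Adaptive multigroup confidence intervals
with constant coverage. \emph{Biometrika} 105, 319--335.

\end{thebibliography}

\end{document}
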